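\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\UU}{\mathcal U}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\ev}{ev}

\title{Morphic and Automatic Numbers: The Spectrum of Irrationality Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the irrationality exponent of every irrational automatic number is rational. The same
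holds for every irrational Mahler number $f(1/b)$, whatever the order of the equation satisfied by
$f$. If an irrational morphic number is generated by a morphism of growth rate $\lambda>1$, then its
irrationality exponent is finite and lies in $\Q(\lambda)$. Conversely, every real algebraic number
$\mu\ge2$ occurs in this way. This solves the first of two problems of Bugeaud, Krieger and Shallit,
and solves the second for morphisms of exponential growth.
\end{abstract}

\section{Introduction}\label{sect:intro}

For an irrational real number $\xi$, the irrationality exponent is
$$
\mu(\xi)=\limsup_{q\to\infty}\ \max_{p\in\Z}\ \frac{-\log|\xi-p/q|}{\log q}\ \in[2,\infty].
$$
We study this exponent when the digits of $\xi$ are produced by iterating a morphism.

Let $\sigma$ be a morphism over a finite alphabet and let $s$ be a letter such that $\sigma(s)$ begins
with $s$ and $|\sigma^n(s)|\to\infty$. The words $\sigma^n(s)$ converge to an infinite word
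$\sigma^\omega(s)$. A real number is \emph{morphic} if its expansion in some base $b\ge2$ is a
letter-to-letter image of such a word. The \emph{growth rate} is
$\lambda=\lim|\sigma^n(s)|^{1/n}$, and the growth is \emph{exponential} if $\lambda>1$, as it is for
all primitive morphisms. The number is \emph{automatic} if $\sigma$ can be chosen to send all letters
to words of one length $k\ge2$; then $\lambda=k$.

Bugeaud, Krieger and Shallit \cite{BKS} considered the exponent $v_b$, which only takes account of
fractions whose denominator is a power of $b$. Their main theorem says that $v_b$ is rational at
automatic numbers and algebraic at morphic numbers. They deduced the same for $\mu(\xi)$ when
$\xi=\sum b^{-n_j}$ with $n_{j+1}\ge2n_j$, since for these numbers
\begin{equation}\label{eq:lacunary}
\mu(\xi)=\limsup_{j\to\infty}\,n_{j+1}/n_j
\end{equation}
by a theorem of Bugeaud \cite{Bu}. They left two problems open, the first of which was also raised by
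Adamczewski and Rivoal \cite{AR}.

\begin{problem}\label{prob:automatic}
Which numbers are irrationality exponents of automatic numbers? Are they all rational?
\end{problem}

\begin{problem}\label{prob:morphic}
Which numbers are irrationality exponents of morphic numbers?
\end{problem}

Automatic numbers are Mahler numbers \cite{Be}, and the same question for this larger class is
Problem~1.2 of \cite{BHWY}. The exponent is known to be finite for automatic numbers \cite{AC}, for
Mahler numbers \cite{BBC}, and for values of Mahler functions at algebraic points \cite{AF}. Every
rational $\mu\ge2$ occurs for an automatic number \cite{Bu}, and every Perron number $\mu\ge2$ for a
morphic one \cite{BKS}. Schaeffer and Shallit \cite{SS} proved rationality for the Diophantine exponent
of an automatic word, which measures approximation by ultimately periodic words. For $\mu$ itself, the
closest result is due to Badziahin \cite{Ba}. He proved rationality for solutions of a first-order
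equation $f(z)=R(z)f(z^k)$, at points whose orbit avoids the zeros and poles of $R$. Rajchert \cite{Ra}
extended this study to inhomogeneous equations of order one.

We solve Problem~\ref{prob:automatic} and its extension to Mahler numbers, and we solve
Problem~\ref{prob:morphic} for morphisms of exponential growth. The case of polynomial growth remains
open.

The proof uses several earlier ideas. Our auxiliary approximations are a form of the graded Pad\'e
approximations of Chudnovsky \cite{Ch}, which Fischler and Rivoal \cite{FR} used for $E$-functions.
Proposition~\ref{prop:quasi} is a relative version of the quasi-equivalence of heights on a curve; see
Habegger \cite{Ha}. Chow forms, of which we use a variant, entered Mahler's method through Nesterenko;
see \cite{AF}. Badziahin \cite{Ba} obtained rationality from the periodicity of certain cancellations,
and so do we. In our setting that periodicity requires a theorem of Skolem--Mahler--Lech type. Over a
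one-dimensional base such a theorem is due to Ghioca and Xie \cite{GX}; we prove the version we need
over a torus.

Section~\ref{sect:results} states the results. Sections~\ref{sect:modules}--\ref{sect:approx} prove a
general theorem on limits of recurrence sequences, and Section~\ref{sect:apply} applies it to morphic
and Mahler numbers. Section~\ref{sect:construct} constructs morphic numbers with a prescribed algebraic
exponent.

\section{Exponents of morphic and Mahler numbers}\label{sect:results}

Our main result is the following.

\begin{thm}\label{thm:morphic}
Let $\xi$ be an irrational morphic number generated by a morphism of growth rate $\lambda>1$. Then
$\mu(\xi)$ is finite and belongs to $\Q(\lambda)$. In particular, the irrationality exponent of an
irrational automatic number is rational.
\end{thm}

A series $f\in\Q[[z]]$ is a \emph{Mahler function} if $\sum_{i=0}^dP_i(z)f(z^{k^i})=0$ for some
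$k\ge2$ and $P_i\in\Q[z]$ with $P_0\ne0$. Solutions of inhomogeneous equations are of this kind too.
If $b$ is an integer with $|b|\ge2$ and $1/b$ lies in the open disc of convergence, then $f(1/b)$ is a
\emph{Mahler number}.

\begin{thm}\label{thm:mahler}
The irrationality exponent of an irrational Mahler number is rational.
\end{thm}

For the converse, recall that $v_b(\xi)$ is the supremum of the $v$ such that $b^n\xi$ is within
$b^{-nv}$ of an integer for infinitely many $n$.

\begin{thm}\label{thm:converse}
Let $b\ge2$ be an integer and $\mu>1$ a real algebraic number. There is an irrational number $\xi$,
morphic of exponential growth in base $b$, with $v_b(\xi)=\mu-1$, and with $\mu(\xi)=\mu$ if $\mu\ge2$.
\end{thm}

Together with the results of \cite{Bu,BKS} recalled above, and the value $v_b=0$ of the Thue--Morse
number, these theorems determine the following sets.

\begin{cor}
\begin{enumerate}
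\item The irrationality exponents of automatic numbers, and those of Mahler numbers, are exactly the
rational numbers $\ge2$.
\item The irrationality exponents of morphic numbers of exponential growth are exactly the real
algebraic numbers $\ge2$.
\item The values of $v_b$ at irrational numbers that are morphic in base $b$ are exactly the real
algebraic numbers $\ge0$.
\end{enumerate}
\end{cor}

The third statement answers another question of \cite{BKS}. Our method does not apply when
$\lambda=1$, a case that includes $\sum b^{-n^2}$ and $\sum b^{-n^3}$.

Theorems~\ref{thm:morphic} and~\ref{thm:mahler} have a common source. A \emph{germ} is a sequence
considered up to finitely many terms, and $\phi$ denotes the shift, $(\phi y)_n=y_{n+1}$.

\begin{defn}\label{def:scale}
A \emph{scale} of growth rate $\lambda>1$ is a finitely generated group $\Gamma$ of germs of integer
sequences, containing the constants and stable under $\phi$, with a positive element $L$ such that
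\begin{enumerate}
\item[(i)] $|\alpha_n|\to\infty$ for every nonconstant $\alpha\in\Gamma$;
\item[(ii)] $L_{n+1}/L_n\to\lambda$, and $\ell(\alpha)=\lim\alpha_n/L_n$ exists in $\R$ for every
$\alpha\in\Gamma$.
\end{enumerate}
Given an integer $b\ge2$, the germs $x^\alpha=(b^{-\alpha_n})_n$ are called \emph{monomials}, and $\OO$
is their $\Q$-linear span.
\end{defn}

\begin{thm}\label{thm:general}
Fix a scale of growth rate $\lambda$ and a base $b$. Let $(g_n)$ be a rational sequence that satisfies,
for large $n$, a nontrivial linear recurrence with coefficients in $\OO$. Suppose that $\xi$ is
irrational and $|\xi-g_n|\le b^{-cL_n}$ for some $c>0$ and all large $n$. Then $\mu(\xi)$ is finite and
belongs to $\Q(\lambda)$.
\end{thm}

\section{Difference modules and widths}\label{sect:modules}

The proof of Theorem~\ref{thm:general} has three steps.
\begin{enumerate}
\item Approximations to $\xi$ of exponent greater than $2$ are values of rational functions in the
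monomials and the shifts of $g$ (Section~\ref{sect:approx}).
\item The height of such a value can be read off from a polynomial relation, on which the shift acts
linearly (Sections~\ref{sect:heights} and~\ref{sect:approx}).
\item The size of the iterates under this action is governed by common factors, and these appear
periodically (Sections~\ref{sect:zeros} and~\ref{sect:canonical}).
\end{enumerate}

Fix a scale and a base, and put $x=x^L$. By (i), a nontrivial combination of monomials whose exponents
are distinct modulo constants has a dominant term at each large $n$. Hence $\OO$ is a Laurent
polynomial ring over $\Q$, and its fraction field $\K$ is a field of germs. Let $\OO_0$ be the span of
the $x^\alpha$ with $\ell(\alpha)=0$, and $\K_0$ its fraction field. On the tori defined by $\OO$ and
$\OO_0$, the shift acts as an isogeny followed by a translation whose coordinates are powers of $b$.
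This map is finite and \'etale. So, for a \emph{prime} $\pp$ of $\OO$, by which we always mean one of
height one, $\ord_\pp(\phi f)=\ord_{\phi^{-1}\pp}(f)$.

By comparing dimensions, $\Gamma\otimes\R$ is the space of all real solutions of the linear recurrence
given by the characteristic polynomial of $\phi$ on $\Gamma$. Therefore it contains
$\theta=(\lambda^n)_n$, and
\begin{equation}\label{eq:theta}
\phi^n\alpha/L_n\longrightarrow\ell(\alpha)\theta\qquad(\alpha\in\Gamma).
\end{equation}
The number $\lambda$ is an algebraic integer and its eigenspace is a line. As
$\ell\circ\phi=\lambda\ell$ and $\ell(L)=1$, we get $\ell(\Gamma)\subset\Q(\lambda)$.

\begin{defn}
For nonzero $v\in\OO^m$, let $\ell_-(v)$ and $\ell_+(v)$ be the least and greatest values of
$\ell(\alpha)$ over the monomials occurring in $v$. Extend them to $\K^m$ by
$\ell_\pm(v/f)=\ell_\pm(v)-\ell_\pm(f)$. The \emph{width} is $\wid=\ell_+-\ell_-$, and the width of a
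prime is that of a generator. With $\ord_\pp(v)$ the least order of a coordinate, put
\begin{equation}\label{eq:H}
H(v)=\wid(v)-\sum_\pp\wid(\pp)\ord_\pp(v).
\end{equation}
\end{defn}

Thus $H(v)$ is the width of a primitive multiple of $v$ in $\OO^m$. We identify polynomials with their
coefficient vectors; widths add when polynomials are multiplied. We have $H(\phi v)=\lambda H(v)$, and
$H(Bv)=H(v)+O(1)$ for fixed $B\in GL_m(\K)$. For $f\in\K^*$ write $\|f\|=H(1,f)$. Then
$\|f^{-1}\|=\|f\|$ and $\|ff'\|\le\|f\|+\|f'\|$, and $\|f\|=0$ exactly when $f\in\K_0$.

A \emph{difference module} is a space $\K^m$ with a map $\Phi v=B\phi(v)$, where $B\in GL_m(\K)$. This
map preserves linear independence. Since $H(\Phi v)=\lambda H(v)+O(1)$, the \emph{canonical width}
$$
\widehat H(v)=\lim_{j\to\infty}\lambda^{-j}H(\Phi^jv)
$$
exists for every $v\ne0$.

A \emph{realization} in a field $F$ is an embedding of $\K$ in the ring of germs of $F$-valued
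sequences that commutes with $\phi$. Besides the original one in $\Q$, there is the
\emph{tautological} realization $f\mapsto(\phi^nf)_n$ in $\K$. Given a realization, a germ is
\emph{holonomic} if its shifts span a finite-dimensional $\K$-space, that is, if it satisfies a
nontrivial linear recurrence over $\OO$. Holonomic germs form a ring. The spans of
$\{\phi^iu:i\ge j\}$ decrease with $j$, so a suitable shift of a holonomic germ $u$ generates a
difference module with $\Phi=\phi$.

\section{Heights and Siegel's lemma}\label{sect:heights}

\begin{defn}
A \emph{height} on a field $E\supset\K$ is a function $h$ from the nonzero finite-dimensional
$\Q$-subspaces of $E$ to $[0,\infty]$ with the following properties. For a single element $y$ we write
$h(y)=h(\Q+\Q y)$, and for several elements $h(y_1,\dots,y_s)$ is the height of their span.
\begin{enumerate}
\item[(H1)] $h$ is monotone, vanishes on lines, and satisfies $h(UV)\le h(U)+h(V)$.
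\item[(H2)] $h(y^m)=mh(y)$ for $m\ge1$, and $h(y)\le h(U)$ if $y$ is a root of a nonzero polynomial
with coefficients in $U$.
\item[(H3)] $h(x^{\alpha_1},\dots,x^{\alpha_s})=\max\ell(\alpha_i)-\min\ell(\alpha_i)$.
\end{enumerate}
\end{defn}

Our heights come from ultrapowers. By Moriwaki \cite[\S3.2 and Theorem~A]{Mo}, a finitely generated
field $F$ of characteristic $0$ carries a measure space $\Omega$ of absolute values with the following
properties. The archimedean ones have finite total measure. For $y\in F^*$ the function
$\log|y|_\omega$ is integrable with integral $0$. Finally, only finitely many points of
$\mathbb P^{s-1}(F)$ have
$$
h_F(y_1:\dots:y_s)=\int_\Omega\max_i\log|y_i|_\omega\,d\omega
$$
below a given bound (the Northcott property). For $F=\Q$ this is the Weil height.

A realization in $F$ has \emph{positive height} if there is $\gamma>0$ such that, for all
$\alpha_1,\dots,\alpha_s$,
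$$
h_F(x^{\alpha_1}_n:\dots:x^{\alpha_s}_n)/L_n\longrightarrow
\gamma\bigl(\max\ell(\alpha_i)-\min\ell(\alpha_i)\bigr).
$$
The original realization has this property with $\gamma=\log b$.

Given such a realization, choose integers $n_i\to\infty$ and a free ultrafilter $\UU$ on the indices
$i$. Let ${}^*F$ be the ultrapower. For $j\ge0$, a germ $y$, and $y_1,\dots,y_s\in{}^*F$, put
$$
\ev_j(y)=(y_{n_i-j})_i\in{}^*F,\qquad
h_j(y_1,\dots,y_s)=\lim_\UU\frac{h_F(y_{1,i}:\dots:y_{s,i})}{\gamma L_{n_i-j}}.
$$
Then $\ev_j=\ev_{j+1}\circ\phi$ and $h_j=\lambda^jh_0$. The function $h_j$ is a height on ${}^*F$ when
$\K$ is embedded by $\ev_j$. Indeed, by the lemmas of Gauss and Gelfond, $h_F$ depends only on the span
and satisfies (H1) and (H2) up to bounded errors, which disappear in the limit.

Let the row $a$ be a basis of a difference module of germs, so that $\phi a=aA$ with
$A\in GL_m(\K)$. Then $h_F(1:a_{n+1})\le h_F(1:a_n)+O(L_n)$. Since $\lambda>1$, there is a constant
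$C_0$ such that
\begin{equation}\label{eq:C0}
h_F(1:a_n)\le C_0\gamma L_n\ \text{ for large }n,\qquad\text{hence}\qquad
h_j(1,\ev_ja)\le C_0\ \text{ for all }j.
\end{equation}

For an integer $M\ge1$, let $V_M$ be the $\Q$-span of the $x^\alpha$ with $0\le\ell(\alpha)<M$. For a
finite set $S\subset\Gamma/(\Z+\Z L)$, let $V_M(S)$ be the span of those whose exponent has its class
in $S$. It has dimension $M|S|$. For any finite nonempty $S_0$, taking for $S$ a large box makes
$|S+S_0|/|S|$ as close to $1$ as we wish.

\begin{lem}\label{lem:siegel}
Let $y_1,\dots,y_s$ be elements of a $\K$-vector space $E$ that span a subspace of dimension at most
$t<s$.
\begin{enumerate}
\item[(a)] If $E$ is a field with a height and $h(y_1,\dots,y_s)\le\eta$, then $\sum c_iy_i=0$ for some
nonzero $c\in\OO^s$ with $\wid(c)\le t(\eta+1)/(s-t)+1$.
\item[(b)] Let $\nu:E\to\R\cup\{\infty\}$ satisfy $\nu(y+y')\ge\min(\nu(y),\nu(y'))$ and
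$\nu(rx^\alpha y)=\ell(\alpha)+\nu(y)$ for $r\in\Q^*$. Suppose that $\nu(y_i)\ge-C$ for all $i$. If
$M,w$ are positive integers with $sM>tw$, then $\nu(\sum c_iy_i)\ge w-C$ for some nonzero
$c\in V_M^s$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (a) put $M=\lfloor t(\eta+1)/(s-t)\rfloor+1$ and $w=M+\lfloor\eta\rfloor+1$, so that $sM>tw$ in
both cases. Suppose that no nonzero $c\in V_M^s$ has the required property. Write the $y_i$, with
coefficients in $\OO$, in a $\K$-basis of their span. Let $S_0$ be the set of classes of the exponents
that occur, and choose $S$ with $sM|S|>tw|S+S_0|$. The space $U=\sum V_M(S)y_i$ has dimension $sM|S|$,
while its $\Q(x)$-span has dimension at most $t|S+S_0|$ over $\Q(x)$.

The sum $U+x^wU+x^{2w}U+\cdots$ is direct. In case (a) this follows from (H2), because
$h(U)\le M+\eta<w=h(x^w)$. In case (b) it holds because $\nu$ maps the nonzero elements of $U$ into
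$[-C,w-C)$. So a $\Q$-basis of $U$ is linearly independent over $\Q(x^w)$, a subfield of index $w$ in
$\Q(x)$. Hence $sM|S|\le wt|S+S_0|$, a contradiction.
\end{proof}

The point of the next proposition is that $C$ does not depend on the coefficients of $\Theta$.

\begin{prop}\label{prop:quasi}
Given $e,D,C_0$ and $\eps>0$, there is a constant $C$ with the following property. Let $E$ be a field
with a height. Let $u_1,\dots,u_e\in E$ be algebraically independent over $\K$, with
$h(1,u_1,\dots,u_e)\le C_0$. Let $r\in E$ have finite height and satisfy $\Theta(u,r)=0$, where
$\Theta\in\K[Z_1,\dots,Z_e,X]$ is irreducible of total degree at most $D$. Then, with
$\delta=\deg_X\Theta$,
$$
|H(\Theta)-\delta h(r)|\le\eps h(r)+C.
$$
\end{prop}

\begin{proof}
Take $\Theta$ primitive over $\OO$, with $\ell_-(\Theta)=0$. Fix an integer $J>D+2$ and put
$m(N)=\binom{N+e}{e}$. Choose $N\ge D$ with $m(N+D)\le(1+J^{-2})m(N-D)$.

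The $s=Jm(N)$ elements $u^\kappa r^i$ with $|\kappa|\le N$ and $0\le i<J$ span a space of height at
most $Jh(r)+NC_0$. The multiples of $\Theta$ give at least $(J-\delta)m(N-D)$ independent relations
among them. So Lemma~\ref{lem:siegel}(a) applies with $t/(s-t)\le(\delta+1/J)/(J-\delta)$. The
relation it provides is $\Theta$ times a nonzero polynomial over $\OO$, by Gauss's lemma. Thus
\begin{equation}\label{eq:upper}
H(\Theta)\le\frac{\delta+1/J}{J-\delta}\bigl(Jh(r)+NC_0+1\bigr)+1.
\end{equation}

For the other direction put $w=\lceil H(\Theta)\rceil$ and $M=\lfloor Jw/(\delta-2/J)\rfloor+1>w$. We
look for a nontrivial solution of
$$
P-X^JQ=\Theta G
$$
in polynomials of degree at most $N$ in $Z$. We require that $P,Q$ have degree less than $\delta$ in
$X$ and coefficients in $V_M(S)$, and that $G$ have degree less than $J$ in $X$ and coefficients in
$V_{M-w}(S)$. There are $(2\delta M+J(M-w))m(N)|S|$ rational unknowns. If $S_0$ consists of $0$ and
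the classes of the exponents in $\Theta$, the number of equations is at most
$$
(J+\delta)M\,m(N+D)\,|S+S_0|\le(J+\delta+2/J)M\,m(N)\,|S|
$$
for a suitable $S$. Since $(\delta-2/J)M>Jw$, there is a solution, and $(P,Q)\ne(0,0)$. Now
$P(u,r)=r^JQ(u,r)$, and these values are not both zero because $P$ and $Q$ have degree less than
$\delta$ in $X$. By (H2),
\begin{equation}\label{eq:lower}
Jh(r)\le M+NC_0+\delta h(r).
\end{equation}
For $J$ large in terms of $D$ and $\eps$, the inequalities \eqref{eq:upper} and \eqref{eq:lower} give
the result.
\end{proof}

\section{Zeros of holonomic sequences}\label{sect:zeros}

We show that holonomic sequences reduced modulo a prime of positive width have ultimately periodic
zero sets. The first lemma treats coefficients in $\K_0$ by the $p$-adic method of \cite{BGT}, with a
periodic point chosen in the manner of \cite{Am}. We use Poonen's theorem \cite{Po} in the following
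form. Let $R$ be the ring of integers of a finite unramified extension of $\Q_p$, with $p$ odd, and let
$\Psi:R^N\to R^N$ be given by restricted power series congruent to the identity modulo $p$. Then, for
each $P\in R^N$, the map $n\mapsto\Psi^n(P)$ is given by restricted power series in $n$.

\begin{lem}\label{lem:generic}
Let $\iota:\K_0\to F$ be an embedding of fields, and let $\beta_0,\dots,\beta_d\in\K_0$ be not all
zero. If $u_n\in F$ and $\sum_i\iota(\phi^n\beta_i)u_{n+i}=0$ for large $n$, then $\{n:u_n=0\}$ is
ultimately periodic.
\end{lem}

\begin{proof}
We may assume that $d\ge1$, that $\beta_i\in\OO_0$ and $\beta_0\beta_d\ne0$, and that the recurrence
holds for all $n\ge0$. Expanding in a basis of $F$ over $\iota(\K_0)$ gives finitely many nonzero
coordinate sequences, each satisfying the recurrence. So we may assume that $F=\K_0$.

Let $\psi$ be the self-map of the torus $\mathbb G_m^e$ corresponding to $\phi$ on $\OO_0$, and let $T$
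be its integer matrix. Choose an odd prime $p\nmid b\det T$ such that the $\beta_i$ are $p$-integral
and $\beta_0\beta_d\not\equiv0\pmod p$. For a large power $q$ of $p$, the solutions of $y^q=\psi(y)$
over $\overline{\mathbb F}_p$ form a coset of a finite group with character group
$\Z^e/(qI-T)\Z^e$. The lattice $(qI-T)\Z^e$ has no short nonzero vectors, so the monomials of
$\beta_0\beta_d$ define distinct characters. These are linearly independent, so some solution $y$ has
$\beta_0\beta_d(y)\ne0$. The $\psi$-orbit of $y$ is its Frobenius orbit. It is therefore periodic and
avoids the zeros of $\beta_0\beta_d$.

Lift $y$ to a point with algebraically independent coordinates in a ring $R$ as above. This embeds
$\K_0$ in $R[1/p]$, and after scaling we have $u_0,\dots,u_{d-1}\in R$. Let $\Psi$ be the map that acts
by $\psi$ on the torus and by the companion matrix of the recurrence on $(u_n,\dots,u_{n+d-1})$.
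Modulo $p$ our starting point $P$ is periodic, and $\Psi$ is defined and \'etale along its orbit. In
the coordinates $P+pX$, an iterate of $\Psi$ is thus given by restricted power series congruent to an
invertible affine map modulo $p$. A further iterate $\Psi^k$ is congruent to the identity. By Poonen's
theorem each sequence $n\mapsto u_{kn+i}$ is a restricted power series in $n$. By Strassmann's theorem
it vanishes identically or has finitely many zeros.
\end{proof}

Let $\pp$ be a prime with $\wid(\pp)>0$, let $F$ be its residue field, and denote reduction by a bar.
Since $\pp\cap\OO_0=0$, reduction embeds $\K_0$ in $F$.

\begin{lem}\label{lem:dichotomy}
One of the following holds.
\begin{enumerate}
\item[(W)] The map $f\mapsto(\overline{\phi^nf})_n$ defines a realization in $F$ of positive height.
\item[(P)] $\lambda$ is an integer, and there is a monomial $z$, transcendental over $\K_0$, such that
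$\phi z=z^\lambda$, $z-1\in\pp$, and $\K$ is finite over $\K_0(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
The map sending $\alpha$ to the function $\chi_\alpha(\omega)=\log|\overline{x^\alpha}|_\omega$ extends
to a linear map $\Gamma\otimes\R\to L^1(\Omega)$. Let $\Gamma_1$ be the group of those $\alpha$ for
which $\overline{x^\alpha}$ is a root of unity. By the Northcott property, the seminorm
$\|\chi_\alpha\|_1=2h_F(1:\overline{x^\alpha})$ has finite balls in $\Gamma/\Gamma_1$. So the kernel of
the linear map is $\Gamma_1\otimes\R$. The group $\Gamma_1$ contains no nonzero constant, and its rank
is at most $1$ because $\pp$ has height one.

Suppose that $\chi_\theta=0$. Then $\theta$ is proportional to some $\vartheta\in\Gamma_1$, so
$\lambda$ is rational and hence an integer. Replacing $\vartheta$ by a multiple, we get
$z=x^\vartheta\equiv1\pmod\pp$. As $\wid(z-1)\ge\wid(\pp)>0$, we have $\ell(\vartheta)\ne0$. Since
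$\ell(\Gamma)\subset\Q$, the group $\ker\ell+\Z\vartheta$ has finite index in $\Gamma$, and (P) holds.

Suppose that $\chi_\theta\ne0$. By \eqref{eq:theta}, $\chi_{\phi^n\alpha}/L_n\to\ell(\alpha)\chi_\theta$
in $L^1$. This gives the condition of positive height, with $\gamma=\int\max(\chi_\theta,0)>0$. It
remains to check that $\overline{\phi^nf}\ne0$ for large $n$ when $0\ne f\in\OO$. Write
$f=\sum f_ix^{\alpha_i}$ with $0\ne f_i\in\OO_0$ and $\ell(\alpha_1)>\ell(\alpha_2)>\cdots$. The
elements $\overline{\phi^nf_i}$ are nonzero and have height $o(L_n)$. Hence
$L_n^{-1}\log|\overline{\phi^n(f_ix^{\alpha_i})}|_\omega\to\ell(\alpha_i)\chi_\theta$ in $L^1$. For
each large $n$ the first term therefore dominates the sum at some $\omega$ with $\chi_\theta(\omega)>0$.
\end{proof}

For the rest of this section we are in case (W), and we use its realization.

\begin{lem}\label{lem:bounded}
Let $\pi\ne0$ be an element of a difference module such that $H(\Phi^j\pi)$ is bounded. Let
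$\sum\beta_i\Phi^i\pi=0$ be a relation of least order. If $f_n\in F$ and $\sum\beta_{i,n}f_{n+i}=0$ for
large $n$, then $\{n:f_n=0\}$ is ultimately periodic.
\end{lem}

\begin{proof}
Since $\Phi$ preserves independence, $\beta_0\ne0$, and we take $\beta_0=1$. Let $I$ be the set of
$i>0$ with $\beta_i\ne0$, and put $p=\gcd I$. Write $\Phi^j\pi=c_j\pi_j$ with $\pi_j$ primitive, hence
of bounded width. The relation $\sum\phi^j(\beta_i)c_{j+i}\pi_{j+i}=0$ is the only one among these
vectors, up to a scalar. By Cramer's rule, $\|\phi^j(\beta_i)c_{j+i}/c_j\|$ is bounded for $i\in I$.

Call $\eta\in\K^*$ a \emph{witness} for $i$ if $\|\phi^j(\eta)c_{j+i}/c_j\|$ is bounded in $j$. If
$\eta$ and $\eta'$ are witnesses for $i>i'$, then $\eta/\phi^{i-i'}\eta'$ is a witness for $i-i'$. By
Euclid's algorithm, $p$ has a witness $\eta$. For $i\in I$, both $\beta_i$ and
$\eta\,\phi^p\eta\cdots\phi^{i-p}\eta$ are then witnesses for $i$. Their quotient $\rho_i$ has
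$\lambda^j\|\rho_i\|=\|\phi^j\rho_i\|$ bounded, so $\rho_i\in\K_0$.

Choose $G_n\in F^*$ with $G_{n+p}=\eta_nG_n$ for large $n$. The sequence $u_n=G_nf_n$ satisfies
$u_n+\sum_{i\in I}\rho_{i,n}u_{n+i}=0$, and Lemma~\ref{lem:generic} applies.
\end{proof}

\begin{prop}\label{prop:sml}
In case (W), every holonomic germ with values in $F$ has an ultimately periodic zero set.
\end{prop}

\begin{proof}
After a shift, the germ $u\ne0$ lies in a difference module $\MM$ of germs, with basis $a$ and
$\phi a=aA$. Let $\mathcal Z$ be its zero set. We show that each free ultrafilter $\UU$ containing
$\mathcal Z$ contains an ultimately periodic subset of $\mathcal Z$. By compactness, finitely many such
subsets then cover $\mathcal Z$ up to a finite set.

Take $n_i=i$, and let $\mathcal N_j$ be the kernel of $\ev_j$ on $\MM$. Then $u\in\mathcal N_0$ and
$\phi\mathcal N_j\subset\mathcal N_{j+1}$. So $\dim\mathcal N_j$ is nondecreasing, and equals some
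$r\ge1$ for all $j\ge j_0$. Choose a maximal independent subfamily of $\ev_ja$. Each remaining member
gives one relation, unique up to a scalar, and these relations form a basis of $\mathcal N_j$. By
\eqref{eq:C0} and Lemma~\ref{lem:siegel}(a), $H$ is bounded on this basis independently of $j$.

Let $y^1,\dots,y^r$ be a basis of $\mathcal N_{j_0}$, and put
$\pi=y^1\wedge\dots\wedge y^r\in\bigwedge^r\MM$. The vector $\Phi^j\pi$ spans
$\bigwedge^r\mathcal N_{j_0+j}$, so $H(\Phi^j\pi)$ is bounded.

Choose $n_0$ such that $A_n$ is invertible and $a_{n+1}=a_nA_n$ for $n\ge n_0$. For $y\in\MM$ with
coordinate column $c$, put $\tilde y_n=A_{n_0}\cdots A_{n-1}c_n$. Then $y_n=a_{n_0}\tilde y_n$, and the
map $y\mapsto\tilde y$ is $\K$-linear and commutes with the shift. So
$\tilde\pi_n=\tilde y^1_n\wedge\dots\wedge\tilde y^r_n$ is nonzero for large $n$, and it satisfies the
recurrence given by the minimal relation of $\pi$. Moreover $y^1_n=\dots=y^r_n=0$ if and only if the
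contraction of $\tilde\pi_n$ with the linear form $a_{n_0}$ is zero. Lemma~\ref{lem:bounded} applies to
each coordinate of this contraction. Hence the set $\mathcal Z'$ of common zeros of $y^1,\dots,y^r$ is
ultimately periodic. Finally, $\mathcal Z'+j_0$ belongs to $\UU$, and it is contained in $\mathcal Z$
up to a finite set because $\phi^{j_0}u\in\mathcal N_{j_0}$.
\end{proof}

\section{The canonical width}\label{sect:canonical}

In this section $v\ne0$ is an element of a difference module with matrix $B$, and $v_j=\Phi^jv$. Any
relation $\sum\beta_iv_i=0$ gives
\begin{equation}\label{eq:rec}
\sum_i\phi^j(\beta_i)v_{j+i}=0\qquad(j\ge0).
\end{equation}
So the coordinates of $v_j$ are holonomic in the tautological realization.

\begin{lem}\label{lem:orders}
Let $\wid(\pp)>0$. For large $j$, the function $j\mapsto\ord_\pp(v_j)$ is affine on each residue class
modulo some integer.
\end{lem}

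\begin{proof}
\emph{Step 1.} Let $(f_j)$ be holonomic in the tautological realization, with $\ord_\pp f_j$ bounded
below. We claim that $\{j:\ord_\pp f_j\ge e\}$ is ultimately periodic for each $e$. After multiplying
by a fixed element of $\K$, we may assume that $\ord_\pp f_j\ge0$.

Consider the derivations $\partial x^\alpha=\chi(\alpha)x^\alpha$, where $\chi:\Gamma/\Z\to\Q$ is
additive. We have $\partial(\phi^jx^\alpha)=\chi(\phi^j\alpha)\phi^jx^\alpha$, and
$\chi(\phi^j\alpha)$ is a linear recurrence sequence. So $(\partial\phi^j\beta)_j$ is holonomic for
$\beta\in\OO$. Differentiating the recurrence of $(f_j)$ now shows that $(\partial f_j)$ is holonomic.
The condition $\ord_\pp f_j\ge e$ means that all derivatives of order less than $e$ vanish modulo
$\pp$. It therefore suffices to treat $e=1$.

In case (W), reduce the recurrence modulo $\pp$ and apply Proposition~\ref{prop:sml}. In case (P), the
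shifts of $(f_j)$ span a finite-dimensional space over $\K_0(z)$. So there is a recurrence with
coefficients in $\OO_0[z]$, not all zero at $z=1$. Its reduction modulo $\pp$ is a nontrivial
recurrence over $\K_0$, and Lemma~\ref{lem:generic} applies.

\emph{Step 2.} We claim that, for some $p$, we have $\ord_\pp(v_j)=sj+O(1)$ on each residue class
modulo $p$, where $s\in\Q$ depends on the class. In case (W) this holds with $s=0$. Indeed
$v_j=B\,\phi(B)\cdots\phi^{j-1}(B)\,\phi^j(v)$, and for large $i$ we have
$\phi^i(B)\in GL_m(\OO_\pp)$ and $\ord_\pp\phi^i(v)=0$.

In case (P), all the primes $\phi^{-i}\pp$ contain $z-1$. So one of them, $\qq=\phi^{-i_0}\pp$,
satisfies $\phi^{-p}\qq=\qq$ for some $p\ge1$, and $\ord_\pp(v_{j+i_0})=\ord_\qq(v_j)+O(1)$. It is
enough to estimate $\ord_\qq(y_j)$, where $y_j=\Phi^{pj}y_0$ and $y_0\ne0$. Let
$y_d=\sum_{i<d}\beta_iy_i$, with $y_0,\dots,y_{d-1}$ independent. Put
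$$
s'=\min_i\frac{\ord_\qq\beta_i}{d-i},\qquad
o\Bigl(\sum_{i<d}c_iy_i\Bigr)=\min_i\,(\ord_\qq c_i+s'i),
$$
and let $i_1$ be the least index attaining the first minimum. On the span of the $y_i$, the function
$o$ differs from $\ord_\qq$ by a bounded amount, and $o(\Phi^py)\ge o(y)+s'$. So $o(y_j)-s'j$ is
nondecreasing, and it is zero for $j\le d$. Suppose it is zero for a last time at $j$. In
$$
y_{j-i_1+d}=\sum_{i<d}\phi^{p(j-i_1)}(\beta_i)\,y_{j-i_1+i},
$$
the term $i=i_1$ has $o=s'(j-i_1+d)$, and every other term has a larger value. This contradicts the
choice of $j$. Hence $o(y_j)=s'j$ for all $j$, which proves the claim.

\emph{Step 3.} Fix a residue class and write $s=e'/e$ with integers $e\ge1$ and $e'$. In case (P) put
$\Delta_j=\prod_{i<j}\phi^i(z-1)$, so that $\ord_\pp\Delta_j=j$. In case (W) put $\Delta_j=1$. For each
coordinate $f_j$ of $v_j$, the sequence equal to $f_j^e\Delta_j^{-e'}$ on the class and to $0$
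elsewhere is holonomic, and its order is bounded below. By Step~1, the bounded function
$e\ord_\pp(v_j)-e'j$ is ultimately periodic on the class.
\end{proof}

\begin{prop}\label{prop:canonical}
We have $\widehat H(v)\in\Q(\lambda)$.
\end{prop}

\begin{proof}
We treat the terms of \eqref{eq:H} separately. Since $\ell_-(v_{j+1})=\lambda\ell_-(v_j)+O(1)$, we have
$\ell_-(v_j)=s\lambda^j+O(1)$ for some real $s$. In \eqref{eq:rec} the least value of $\ell_-$ is
attained by two terms. Letting $j\to\infty$, we get
$\ell_-(\beta_i)+s\lambda^i=\ell_-(\beta_{i'})+s\lambda^{i'}$ for some $i\ne i'$. Hence
$s\in\Q(\lambda)$. The same argument applies to $\ell_+$.

Put $G_j=\sum_\pp\wid(\pp)\ord_\pp(v_j)$. The corresponding sum for $\phi v_j$ is $\lambda G_j$, so
$$
G_{j+1}-\lambda G_j=\sum_\pp\wid(\pp)\bigl(\ord_\pp(v_{j+1})-\ord_{\phi^{-1}\pp}(v_j)\bigr).
$$
As $v_{j+1}=B\phi(v_j)$, each difference in this sum is bounded, and it vanishes unless $\pp$ is one of
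the finitely many primes with $B\notin GL_m(\OO_\pp)$. If $\pp$ has positive width, so does
$\phi^{-1}\pp$. By Lemma~\ref{lem:orders} the difference is then bounded and eventually affine on
residue classes, hence ultimately periodic. Therefore
$$
\lim_{j\to\infty}\lambda^{-j}G_j=G_0+\sum_{j\ge0}\lambda^{-j-1}(G_{j+1}-\lambda G_j)\in\Q(\lambda).
\qedhere
$$
\end{proof}

\section{Rational approximations}\label{sect:approx}

We return to the original realization and to the hypotheses of Theorem~\ref{thm:general}. Let $\MM$ be
the difference module generated by a suitable shift of $g$. Let $a=(a_1,\dots,a_m)$ be a basis, with
$\phi a=aA$, and let $C_0$ be as in \eqref{eq:C0}. Given $(n_i)$ and $\UU$, define, for real germs and
for elements of ${}^*\R$ respectively,
$$
\nu(y)=\liminf_{n\to\infty}\frac{-\log|y_n|}{L_n\log b},\qquad
\nu_j(y)=\lim_\UU\frac{-\log|y_i|}{L_{n_i-j}\log b}.
$$
Then $\nu_j=\lambda^j\nu_0$ and $\nu_j(\ev_jy)\ge\nu(y)$, and $|\nu_j(y)|\le h_j(y)$ for nonzero
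$y\in{}^*\Q$. Also $\nu(\xi-\phi^ig)\ge c\lambda^i$, so $\xi$ is approximated to any order by elements
of $\MM$.

Let $E_j\subset{}^*\Q$ be the field generated by $\ev_j\K$ and $\ev_ja$. These fields increase with
$j$. Their union $E$ is countable, and its elements have finite height.

\begin{prop}\label{prop:values}
For every nonzero $r\in E$, both $h_0(r)$ and $\nu_0(r)$ lie in $\Q(\lambda)$.
\end{prop}

\begin{proof}
Since $A$ is invertible and $\K$ is finite over $\phi\K$, the transcendence degree $e$ of $E_j$ over
$\ev_j\K$ does not depend on $j$. Choose an $m\times e$ matrix $\Lambda$ over ${}^*\Z$ whose entries
have height $0$ and are algebraically independent over $E$. This is possible by the countable
saturation of ultrapowers, because any finite subset of these countably many conditions is satisfied
by ordinary integers. Put $u^{(j)}=\ev_j(a)\Lambda$. By the Jacobian criterion, the entries of
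$\Lambda$ and $u^{(j)}$ form a transcendence basis of $E_j(\Lambda)$ over $\ev_j\K$. By \eqref{eq:C0},
$h_j(1,\Lambda,u^{(j)})\le C_0$.

For $j$ so large that $r\in E_j$, let $\Theta_j\in\K[Y,Z,X]$ be irreducible with
$\ev_j(\Theta_j)(\Lambda,u^{(j)},r)=0$. Here $Y$ is an $m\times e$ matrix of indeterminates and $Z$ is
a row of $e$ more. As $\Lambda$ is algebraically independent over $E$, we have the identity
$$
\ev_j(\Theta_j)\bigl(Y,\ev_j(a)Y,r\bigr)=0
$$
in $E[Y]$. Now $\ev_j(a)=\ev_{j+1}(a)\ev_{j+1}(A)$. Substituting $Y=\ev_{j+1}(A)^{-1}\Lambda$, we see
that $\Theta_{j+1}$ divides
$$
\Phi\Theta_j:=(\phi\Theta_j)(A^{-1}Y,Z,X).
$$
The map $\Phi$ preserves the total degree and the degree in $X$, and it makes the polynomials of
bounded degree into a difference module. The total degree of $\Theta_j$ is thus nonincreasing. So, from
some $j_0$ on, $\Theta_{j+1}$ is a scalar multiple of $\Phi\Theta_j$, and $\delta=\deg_X\Theta_j\ge1$
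is constant.

Apply Proposition~\ref{prop:quasi} to the height $h_j$. For each $\eps>0$ there is $C$, independent of
$j$, with
$$
|H(\Theta_j)-\delta\lambda^jh_0(r)|\le\eps\lambda^jh_0(r)+C.
$$
Hence $\delta h_0(r)=\lambda^{-j_0}\widehat H(\Theta_{j_0})$, which lies in $\Q(\lambda)$ by
Proposition~\ref{prop:canonical}.

For the second assertion we may replace $r$ by $1/r$ and assume that $\nu_0(r)\le0$. Take an integer
$w>h_0(r)$ and put $y=\ev_0(x^{-w})$, an element of ${}^*\Z$. The numbers $r$ and $r+y$ have the same
denominator, and $\nu_0(r+y)=-w$. The Weil height of a rational number is the logarithm of its
denominator plus $\log^+$ of its absolute value. Therefore
$\nu_0(r)=h_0(r+y)-h_0(r)-w\in\Q(\lambda)$.
\end{proof}

Let $W(M,N)$ be the $\Q$-span of the germs $fa^\kappa$ with $f\in V_M$ and $|\kappa|\le N$.

\begin{lem}\label{lem:pade}
Let $0<\eps<1$. There are $N$ and $C\ge NC_0$ such that, for every $M\ge1$, there exist
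$P,Q\in W(M,N)$, not both zero, with
$$
\nu(Q\xi-P)\ge\frac{2M}{1+\eps}-C.
$$
For every $j$ the same holds, with the same $N$ and $C$, for $\ev_jW(M,N)$ and $\nu_j$.
\end{lem}

\begin{proof}
The proof is the same in both settings. Let $t(k)$ be the dimension of the $\K$-span of the $a^\kappa$
with $|\kappa|\le k$, or of their images under $\ev_j$. Since $1\le t(k)\le(k+1)^m$, there is $N$,
depending only on $m$ and $\eps$, such that $t(k+1)\le(1+\eps)t(k)$ for some $k\le N$. Choose a basis
$y_1,\dots,y_{t(k)}$ of this span among the $a^\kappa$, and choose $g'\in\MM$ with
$\nu(\xi-g')\ge2M$.

The $2t(k)$ elements $y_l$ and $g'y_l$ span a space of dimension at most $(1+\eps)t(k)$, and they have
$\nu\ge-NC_0$. Apply Lemma~\ref{lem:siegel}(b) with $w=\lceil2M/(1+\eps)\rceil-1$. It gives
$P,Q\in\sum V_My_l$ with $\nu(Qg'-P)\ge w-NC_0$. They are not both zero, because the $y_l$ are
independent. Since $\nu(Q(\xi-g'))\ge2M-NC_0$, we may take $C=NC_0+1$.
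\end{proof}

\begin{lem}\label{lem:finite}
The exponent $\mu(\xi)$ is finite.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:pade} to germs, with $\eps=1/2$ and $M$ so large that $\nu(Q\xi-P)\ge M'+4$, where
$M'=M+C$. For large $n$, both $|Q_n|$ and the common denominator of $P_n$ and $Q_n$ are at most
$b^{(M'+1)L_n}$, while $|Q_n\xi-P_n|\le b^{-(M'+3)L_n}$. Consequently, if
\begin{equation}\label{eq:window}
q\le b^{L_n}\qquad\text{and}\qquad|\xi-p/q|\le b^{-(2M'+4)L_n},
\end{equation}
then $Q_np/q-P_n$ is too small to be nonzero.

The germs $P$ and $Q$ are holonomic, so they satisfy a common monic recurrence over $\K$, of order $d$
say. Suppose that $\mu(\xi)=\infty$. As $L_{n+1}/L_n$ is bounded, infinitely many fractions $p/q$
satisfy \eqref{eq:window} for $d$ consecutive large values of $n$. For each of them the recurrence
shows that $pQ-qP$ is the zero germ. Two distinct fractions give $P=Q=0$, a contradiction.
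\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:general}}]
By Lemma~\ref{lem:finite} we may assume that $2<\mu=\mu(\xi)<\infty$. Choose reduced fractions
$p_i/q_i$ with $q_i\to\infty$ and $-\log|\xi-p_i/q_i|/\log q_i\to\mu$. Define $n_i$ by
$b^{L_{n_i}}\le q_i<b^{L_{n_i+1}}$, and fix a free ultrafilter. The element
$\rho=(p_i/q_i)_i\in{}^*\Q$ satisfies
$$
1\le h_0(\rho)\le\lambda,\qquad\nu_0(\xi-\rho)=\mu\,h_0(\rho).
$$

We claim that $\rho\in E$. Choose $0<\eps<1/2$ with $2+4\eps<\mu$. For given $j$, put
$\eta=h_j(\rho)\ge\lambda^j$ and $M=\lceil(1+4\eps)\eta\rceil$. Let $P,Q\in\ev_jW(M,N)$ be given by
Lemma~\ref{lem:pade}. Since $h_j(1,P,Q)\le M+C$ and $\nu_j(Q)\ge-C$, we have
$$
h_j(Q\rho-P)\le(2+4\eps)\eta+C+1,\qquad
\nu_j(Q\rho-P)\ge\min\Bigl(\frac{2+8\eps}{1+\eps},\,\mu\Bigr)\eta-C.
$$
The minimum exceeds $2+4\eps$, and $C$ does not depend on $j$. For large $j$ we thus have
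$\nu_j(Q\rho-P)>h_j(Q\rho-P)$, which forces $Q\rho=P$. Then $Q\ne0$, and $\rho=P/Q\in E_j$.

Finally choose $g'\in\ev_0\MM$ with $\nu_0(\xi-g')>\nu_0(\xi-\rho)$. Then
$\mu=\nu_0(g'-\rho)/h_0(\rho)$, and this lies in $\Q(\lambda)$ by Proposition~\ref{prop:values}.
\end{proof}

\section{Morphic numbers and Mahler numbers}\label{sect:apply}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:morphic}}]
We may assume that $0<\xi<1$ and that every letter occurs in $\sigma^\omega(s)$. Then $\lambda$ is the
spectral radius of the incidence matrix of $\sigma$. Consider the set formed by $1$ and the nonzero
eigenvalues of this matrix. Replacing $\sigma$ by a power, we may assume that no quotient of two
distinct members of this set is a root of unity. This replaces $\Q(\lambda)$ by a subfield. By the
Perron--Frobenius theorem, $\lambda$ is now the only eigenvalue of modulus $\lambda$.

Let $\Gamma$ be generated by $1$ and the germs $(|\sigma^n(t)|)_n$, where $t$ runs over the letters,
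and put $L_n=|\sigma^n(s)|$. The group $\Gamma$ is stable under $\phi$ and consists of nondegenerate
linear recurrence sequences. By the Skolem--Mahler--Lech theorem, a nonconstant one takes each value
only finitely often. This gives (i) in Definition~\ref{def:scale}. Each $\alpha\in\Gamma$ has the form
$\Pi_\alpha(n)\lambda^n+O(\lambda_1^n)$, with a polynomial $\Pi_\alpha$ and $\lambda_1<\lambda$. We
have $\Pi_L\ne0$, and $\deg\Pi_\alpha\le\deg\Pi_L$ because each letter occurs in some $\sigma^j(s)$.
This gives (ii).

Let $\tau$ be the coding of letters by digits. For a word $u=u_1\cdots u_l$ put
$[u]=\sum\tau(u_i)b^{-i}$, so that $[uu']=[u]+b^{-|u|}[u']$. Since
$\sigma^{n+1}(t)=\sigma^n(\sigma(t))$, the $\K$-span of the germs $([\sigma^n(t)])_n$ is stable under
$\phi$. Hence $g_n=[\sigma^n(s)]$ is holonomic. As $|\xi-g_n|\le b^{-L_n}$,
Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:mahler}}]
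Let $\xi=f(1/b)$ and $z_n=b^{-k^n}$. The column $\mathbf f=(f(z^{k^i}))_{0\le i<d}$ satisfies
$\mathbf f(z)=A(z)\mathbf f(z^k)$ for a matrix $A$ over $\Q(z)$. Choose $n_0\ge1$ such that $A$ has no
pole at $z_n$ for $n\ge n_0$. Iterating, we get $f(z)=R(z)\mathbf f(z^{k^{n_0}})$ for a row $R$ of
rational functions, whose poles at $1/b$ have order at most $e$, say.

Let $\mathbf g$ be the column formed by the $(z\,d/dz)^i\mathbf f$ with $0\le i\le e$. Expanding at
$1/b$ shows that $\xi=a_{n_0}\mathbf g(z_{n_0})$ for a rational row $a_{n_0}$. Differentiating the
system gives $\mathbf g(z)=A_1(z)\mathbf g(z^k)$, where $A_1$ has no pole at $z_n$ for $n\ge n_0$. Put
$a_{n+1}=a_nA_1(z_n)$. Then $\xi=a_n\mathbf g(z_n)$, and the entries of $a_n$ are at most $|z_n|^{-C}$
in absolute value, for a constant $C$.

Let $\mathbf g_T$ be the Taylor polynomial of $\mathbf g$ of degree $T>C+1$, and put
$g_n=a_n\mathbf g_T(z_n)$. Then $|\xi-g_n|\le|z_n|$ for large $n$. Take the base $|b|$ and the scale
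generated by $1$ and $L_n=k^n$. Then $(z_n)=\pm x$, so $g$ lies in the $\K$-span of the entries of $a$,
which is stable under $\phi$. Theorem~\ref{thm:general} applies with $\lambda=k$.
\end{proof}

\section{Algebraic numbers as irrationality exponents}\label{sect:construct}

The construction refines the one given for Perron numbers in \cite{BKS}: we place several nonzero
digits in each round of the iteration.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:converse}}]
For $\mu=2$ take $\sum b^{-2^j}$ and use \eqref{eq:lacunary}. Otherwise put $\rho_*=2$ if $\mu>2$, and
$\rho_*=1$ if $\mu<2$. Every real number field is generated by a Pisot number
\cite[Chapter~I]{Sa}, and then also by each of its powers. So there are arbitrarily large Pisot numbers
$\lambda$ with $\Q(\lambda)=\Q(\mu)$. The intervals $(\rho_*^{\,i},\mu^i)$ cover all large reals, and
$\Q(\lambda)$ is dense in $\R$. We can therefore choose $\lambda$ and write
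$$
\lambda=\rho_1\cdots\rho_J,\qquad\rho_1=\mu,\qquad
\rho_2,\dots,\rho_J\in\Q(\lambda)\cap(\rho_*,\mu).
$$
Put $c_0=1$ and $c_i=\rho_1\cdots\rho_i$.

By Lind's theorem \cite[Theorem~11.1.4]{LM}, $\lambda$ is the spectral radius of a primitive
nonnegative integer matrix $A$, of size $d$ say. Let $\sigma$ be a morphism with incidence matrix $A$,
and let $l$ be a positive left eigenvector with entries in $\Q(\lambda)$. There is a positive column
$y_*$ such that $\lambda^{-n}A^ny\to(ly)y_*$ for all $y$. The set $l\Q^d$ is a nonzero subspace of
$\Q(\lambda)$ stable under multiplication by $\lambda$, so it is the whole field. Choose $y_i\in\Q^d$
with $ly_i=c_i-c_{i-1}>0$. For suitable positive integers $n$ and $N$, all the $NA^ny_i$ have positive
integer entries. They are thus the vectors of letter counts of words $u_1,\dots,u_J$, and
$$
|\sigma^m(u_i)|\sim\kappa(c_i-c_{i-1})\lambda^m\qquad(m\to\infty)
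$$
with one constant $\kappa>0$.

Add two letters $s$ and $t$, with $\sigma(t)=t$ and $\sigma(s)=s\,u_1t\,u_2t\cdots u_Jt$. The growth
rate is $\lambda$, and
$$
\sigma^\omega(s)=s\prod_{m\ge0}\bigl(\sigma^m(u_1)\,t\cdots\sigma^m(u_J)\,t\bigr).
$$
Code $t$ by $1$ and every other letter by $0$. We obtain an irrational number $\xi=\sum b^{-n_j}$, where
$n_j$ is the position of the $j$-th $t$. Summing the lengths gives $n_{Jm+i}\sim\kappa c_i\lambda^m$
for $1\le i\le J$. So the limit points of $n_{j+1}/n_j$ are $\rho_1,\dots,\rho_J$, the largest being
$\mu$, and $v_b(\xi)=\mu-1$. If $\mu>2$, then $n_{j+1}\ge2n_j$ for large $j$. Applying
\eqref{eq:lacunary} to a rational translate of $\xi$ gives $\mu(\xi)=\mu$.
\end{proof}

\end{document}
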